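\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{tikz,xspace,hyperref}

\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem,style=definition]{definition}

\let\eps\varepsilon
\let\leq\leqslant
\let\geq\geqslant
\newcommand{\Oh}[1]{\mathcal{O}{\left(#1\right)}}
\newcommand{\Ot}[1]{\widetilde{\mathcal{O}}{\left(#1\right)}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\monoconv}{\ensuremath{\mathsf{MonoConvolution}}\xspace}
\newcommand{\monoeq}{\ensuremath{\mathsf{MonoEqConvolution}}\xspace}

\title{Intermediate Convolutions in Truly Sub-$n^{1.5}$ Time:\\
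3SUM, Hamming Distances, and Matrix Non-Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A number of convolution problems have $\widetilde{O}(n^{1.5})$ time algorithms that balance the FFT against brute force. Lincoln, Polak and Vassilevska Williams proved that one of these ``intermediate'' problems, monochromatic convolution, is fine-grained equivalent to $3$SUM. The recent subquadratic algorithms for $3$SUM therefore speed it up. The better known members of the family, namely Equality, Dominance, Min-Max and Minimum Witness convolution, have stayed at the exponent $1.5$, in the first case since 1987.

We extend the equivalence with $3$SUM to monochromatic \emph{equality} convolution, a more general problem that also captures Min-Max convolution, and we solve all of the above problems deterministically in $O(n^{1.5-\delta})$ time, for a small constant $\delta>0$. In particular, the exact Hamming distances between a length-$m$ pattern and all windows of a length-$n$ text can be computed in $O(nm^{1/2-\delta})$ time.

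The main tool is an algorithm for a batch of convolutions of sparse length-$n$ vectors that spends polynomially less than $n$ time per convolution. It combines rectangular matrix multiplication with a strengthening of the Dvir--Liu theorem that Fourier matrices are not rigid.
\end{abstract}

\section{Introduction}

The Fast Fourier Transform (FFT) computes the convolution $(a*b)_k=\sum_{i+j=k}a_ib_j$ of two length-$n$ sequences in $\Oh{n\log n}$ time. When the sum or the product is replaced by another operation, the FFT no longer applies directly. For many natural operations it can still be combined with brute force, and the resulting running time is $\Ot{n^{3/2}}$.

The oldest example is Equality convolution, which counts, for each $k$, the pairs $i+j=k$ with $a_i=b_j$. This is the task of computing the Hamming distance between a pattern and every window of a text. Abrahamson~\cite{Abr87} and Kosaraju~\cite{Kos87} solved it in $\Ot{n^{3/2}}$ time in 1987. Later exact algorithms removed logarithmic factors, reaching $\Oh{n^{3/2}}$ with randomization~\cite{CJVX23} and $\Oh{n^{3/2}\sqrt{\log\log n}}$ without it~\cite{JX24}. The exponent $3/2$ remains the benchmark in the most recent work on approximating these distances~\cite{FKN26}. The same exponent is known for Dominance convolution~\cite{AF95}, Min-Max convolution~\cite{Kos89} and Minimum Witness convolution~\cite{LP18}.

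Lincoln, Polak and Vassilevska Williams~\cite{LPV20} called these problems \emph{intermediate}, and asked whether they can be solved faster or related to the central problems of fine-grained complexity. Their main result on convolutions concerns \monoconv, in which one is given sequences $a,b,c$ and decides for each $k$ whether $a_i=b_j=c_k$ for some $i+j=k$. They proved that \monoconv is in $\Oh{n^{3/2-\delta}}$ time for some $\delta>0$ if and only if $3$SUM is in $\Oh{n^{2-\eps}}$ time for some $\eps>0$.

In 2026 this equivalence turned into an algorithm. Alman and Vassilevska Williams~\cite{AV26} gave a deterministic $\Oh{n^{1.9992}}$ time algorithm for $3$SUM, and noted the resulting speedup for \monoconv. Randomized algorithms now reach $\Oh{n^{1.965}}$~\cite{CIMY26} and $\Oh{n^{1.921}}$~\cite{Car26}. However, none of the four classical problems above was known to reduce to $3$SUM, and we know of no polynomial improvement for any of them.\footnote{Fischer, Jin and Xu~\cite{FJX26} showed that Min-Max convolution needs $n^{3/2-o(1)}$ time under the Strong Min-Plus Convolution Hypothesis. That hypothesis is refuted by~\cite{AV26}, so there is no conflict with our results.}

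\begin{center}
\emph{Is \monoconv an exception, or can the exponent $3/2$ be beaten\\ for the whole family of intermediate convolutions?}
\end{center}

\subsection{Our contributions}

We show that it can be beaten for every intermediate convolution problem named in~\cite{LPV20}. Figure~\ref{fig:map} summarizes the reductions.

\begin{figure}[t]
\centering
\begin{tikzpicture}[every node/.style={align=center,font=\small},every edge/.style={draw,thick}]
\node (mono) at (0,2.2) {\monoconv};
\node (sum) at (0,0) {$3$SUM};
\node (eq) at (5,2.2) {\monoeq};
\node (batch) at (5,0) {batched sparse\\convolutions (Thm.~\ref{thm:batch})};
\node (mm) at (11,2.2) {Min-Max,\\$(\min,\leq)$, $(\min,=)$};
\node (ham) at (11,0) {Equality, Dominance,\\Minimum Witness};
\path[<->] (mono) edge[dashed] node[left] {\cite{LPV20}} (sum);
\path[->] (mono) edge[dashed] (eq);
\path[->] (eq) edge node[below right] {Thm.~\ref{thm:main}} (sum);
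\path[->] (eq) edge node[right] {Thm.~\ref{thm:main}} (batch);
\path[->] (mm) edge node[above] {Thm.~\ref{thm:minmax}} (eq);
\path[->] (ham) edge node[above] {Thm.~\ref{thm:direct}} (batch);
\end{tikzpicture}
\caption{Each arrow leads from a problem to a subroutine used to solve it. Dashed arrows were known or are immediate. The algorithm for \monoeq needs both of its subroutines.}
\label{fig:map}
\end{figure}

\paragraph*{Reductions to $3$SUM.}
In \monoeq the entries of $a,b,c$ are called colors, and the positions of two of the three sequences also carry labels. A triple $i+j=k$ counts only if its three colors agree and its two labels agree. This is the convolution analogue of the Monochromatic Equality Triangle problem of Vassilevska Williams and Xu~\cite{VX20}. It is solvable in $\Ot{n^{3/2}}$ time by the usual method, and it becomes \monoconv when all labels are equal. Our main theorem extends the reduction of~\cite{LPV20} to this problem.

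\begin{restatable}{theorem}{ThmMain}\label{thm:main}
If $3$SUM is in $\Oh{n^{2-\eps}}$ time for some $\eps>0$, then \monoeq is in $\Oh{n^{3/2-\delta}}$ time for some $\delta>0$. The reduction is deterministic.
\end{restatable}

Since~\cite{LPV20} reduces $3$SUM to the special case \monoconv, all three problems are fine-grained equivalent. The labels make the new problem considerably more expressive.

\begin{restatable}{theorem}{ThmMinMax}\label{thm:minmax}
If \monoeq is in $T(n)$ time, then Min-Max convolution, $(\min,\leq)$-convolution and $(\min,=)$-convolution are in $\Oh{T(2n)\log^3 n}$ time.
\end{restatable}

Combining both theorems with the $3$SUM algorithm of~\cite{AV26} gives the following.

\begin{corollary}
For some $\delta>0$, \monoeq and the Min-Max, $(\min,\leq)$ and $(\min,=)$ convolutions are in deterministic $\Oh{n^{3/2-\delta}}$ time.
\end{corollary}

\paragraph*{Direct Algorithms.}
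For the remaining problems we do not need a $3$SUM algorithm at all.

\begin{restatable}{theorem}{ThmDirect}\label{thm:direct}
For some $\delta>0$, the Equality, Dominance and Minimum Witness convolutions are in deterministic $\Oh{n^{3/2-\delta}}$ time. Text-to-pattern Hamming distances, for a text of length $n$ and a pattern of length $m\leq n$, can be computed exactly in deterministic $\Oh{nm^{1/2-\delta}}$ time.
\end{restatable}

\paragraph*{Batches of Sparse Convolutions.}
The obstacle behind all these results appears already with a single color and $\sqrt n$ labels, each occurring $\sqrt n$ times. One label costs $n$ by brute force and $\Ot{n}$ by the FFT. A subquadratic $3$SUM algorithm is of no direct help, because the unlabelled sequence contributes $n$ numbers rather than $\sqrt n$. We get around this by processing many labels together. Below, sparse vectors are given as lists of their nonzero entries.

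\begin{restatable}{theorem}{ThmBatch}\label{thm:batch}
For every $\eta>0$ there is $\delta\in(0,1/2]$ such that each of the following tasks, on integer vectors of length $n$ and with $t\leq n$, takes deterministic time
\[\Oh{t\,n^{1-\delta}+(n+s)\,n^{\eta}}.\]
\begin{enumerate}
\item[(a)] Given $x^1,\dots,x^t$ and $y^1,\dots,y^t$ with $s$ nonzero entries in total, compute $\sum_\ell x^\ell*y^\ell$.
\item[(b)] Given $z$, vectors $x^1,\dots,x^t$ and index sets $W_1,\dots,W_t$, where $\sum_\ell(|\mathrm{supp}\,x^\ell|+|W_\ell|)\leq s$, compute $(x^\ell*z)_w$ for all $\ell$ and all $w\in W_\ell$.
\end{enumerate}
\end{restatable}

The proof represents the Fourier transform of a sparse vector by a sparse vector and a few tables of size $n^{1-\Omega(1)}$. We multiply such transforms, and add up the products, without expanding them. This last step uses rectangular matrix multiplication. Some form of fast matrix multiplication is to be expected, since Theorem~\ref{thm:direct} implies a subcubic algorithm for Boolean matrix multiplication (an observation of Indyk, see~\cite{GU18}).

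The short representation comes from matrix non-rigidity. Let $F_d$ be the $d\times d$ Fourier matrix, $F_d[u,v]=e^{2\pi\ii uv/d}$. Following Alman and Williams' result for Hadamard matrices~\cite{AW17}, Dvir and Liu~\cite{DL20} showed that $F_d$ is a sparse matrix plus a matrix of rank $d/\exp((\log d)^{c})$, for a constant $0<c<1$. We need a polynomial saving in the rank, and we derive it from their theorem.

\begin{restatable}{theorem}{ThmRigid}\label{thm:rigid}
For every $\beta>0$ there are an integer $q\geq2$ and $\theta\in(0,1]$ such that for every power $d\geq q$ of $q$ we have $F_d=S+PQ$, where $S$ has at most $d^\beta$ nonzero entries in each row and column, $P$ is $d\times r$, $Q$ is $r\times d$, and $r\leq d^{1-\theta}$. The entries have absolute value $d^{O(1)}$. For every constant $c$ they can be computed to within $d^{-c}$, preserving the sparsity bound, in $\Oh{d^5}$ time.
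\end{restatable}

Several ingredients come from earlier work. The proof of Theorem~\ref{thm:rigid} uses Bluestein's identity~\cite{Blu70} and the diagonalization argument of~\cite{DL20}. Expanding a Kronecker power of ``sparse plus low rank'' is familiar from~\cite{DL20,Alm21,Kiv21}. Non-rigidity has been used before to build small circuits~\cite{Alm21} and to lower the leading constant of the FFT~\cite{AR23}. Our reductions follow~\cite{LPV20} in splitting by frequency and in using parallel binary search. They turn comparisons into equalities of binary prefixes in the standard way, as in~\cite{LUW19,VX20}.

The constants $\delta$ that we obtain are very small, and we have not computed them. For \monoconv itself, plugging the fastest $3$SUM algorithm into~\cite{LPV20} gives a better exponent than Theorem~\ref{thm:main}. The gain here is in the range of problems for which the exponent drops below $3/2$.

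\section{Preliminaries}

We write $[n]=\{0,\dots,n-1\}$, index sequences from $0$, and denote the entrywise product of vectors by $\circ$. The model is the word RAM with $\Oh{\log n}$-bit words, and all input numbers are integers of absolute value $n^{O(1)}$. We first define the problems and then state the known results that we use.

\subsection{Problems in \texorpdfstring{$\Ot{n^{1.5}}$}{O(n\^{}1.5)} time}

\begin{definition}[Intermediate convolutions]
Given sequences $a,b$ of length $n$, compute for every $k\in[2n-1]$ the following value, where $(i,j)$ ranges over the pairs with $i+j=k$ and $\min\emptyset=\infty$.
\begin{center}
\begin{tabular}{ll@{\qquad}ll}
Equality: & $\#\{(i,j):a_i=b_j\}$ & Min-Max: & $\min\max(a_i,b_j)$\\
Dominance: & $\#\{(i,j):a_i\leq b_j\}$ & $(\min,\leq)$: & $\min\{b_j:a_i\leq b_j\}$\\
Minimum Witness: & $\min\{i:a_i=b_j=1\}$ & $(\min,=)$: & $\min\{b_j:a_i=b_j\}$
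\end{tabular}
\end{center}
For Minimum Witness the sequences are Boolean.
\end{definition}

\begin{definition}[\monoeq]
The input consists of three sequences $a,b,c$ of $n$ colors each. In two of them, specified by the input, every position also has a label. A triple $(i,j,k)$ with $i+j=k$ is a \emph{match} if $a_i=b_j=c_k$ and the two labelled positions of the triple have equal labels. Decide for every $k$ whether there is a match $(i,j,k)$.
\end{definition}

A position can be \emph{switched off} by giving it a color that occurs nowhere else.

\subsection{Problems in subquadratic time}

\begin{definition}[$3$SUM and All-Integers $3$SUM]
Given sets $A,B,C$ of at most $n$ integers, $3$SUM asks whether $C\cap(A+B)$ is nonempty, and All-Integers $3$SUM asks to list it.
\end{definition}

\begin{lemma}[Vassilevska Williams, Williams~\cite{VW18}]\label{lem:allints}
An $\Oh{n^{2-\eps}}$ time algorithm for $3$SUM, with $0<\eps\leq 1$, yields an $\Ot{n^{2-\eps/2}}$ time algorithm for All-Integers $3$SUM.
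\end{lemma}
\begin{proof}
We recall the standard deterministic argument. Sort each set and cut it into blocks of $\lceil\sqrt n\rceil$ elements. For a fixed difference $i-j$, the intervals spanned by the sumsets $A_i+B_j$ are disjoint, and so are the intervals spanned by the blocks $C_l$. Hence $\Oh{\sqrt n}$ pairs of these intervals intersect, and only $\Oh{n}$ triples of blocks can contain a solution. For each such triple, while it has a solution, find an element of $C_l\cap(A_i+B_j)$ by binary search, report it, and delete it from $C$. This makes $\Oh{n\log n}$ calls of size $\Oh{\sqrt n}$.
\end{proof}

If the $3$SUM algorithm is randomized, we repeat every call $\Oh{\log n}$ times and take the majority.

\subsection{Rectangular matrix multiplication}

Let $\omega(1,1,K)$ be the exponent of multiplying an $m\times m$ matrix by an $m\times m^K$ matrix. It is unchanged when the three dimensions are permuted. Lotti and Romani~\cite{LR83} proved that $\omega(1,1,K)-K\to1$ as $K\to\infty$ (see~\cite{Uzn26} for a recent explicit rate). Cutting the long dimension into pieces of length $m^K$ gives the form that we need.

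\begin{lemma}[Lotti, Romani~\cite{LR83}]\label{lem:mm}
For every $\gamma>0$ there is an integer $K\geq1$ such that, for all $m$ and $t$, products of shape $(m\times m)\cdot(m\times t)$ and $(m\times t)\cdot(t\times m)$ take $\Oh{(t+m^K)\,m^{1+\gamma}}$ arithmetic operations.
\end{lemma}

The algorithm applies a fixed bilinear identity with rational coefficients recursively. So when $m,t\leq n^{O(1)}$ and the entries have $\Oh{\log n}$ bits, so do all intermediate numbers.

\subsection{Non-rigidity of Fourier matrices}

Dvir and Liu~\cite{DL20} proved that there are constants $c_1,c_2>0$ such that, for every small $\varphi>0$ and all sufficiently large $m$, changing at most $m^\varphi$ entries in each row and column of $F_m$ lowers its rank over $\mathbb{C}$ to at most $m/\exp(\varphi^{c_1}(\log m)^{c_2})$. A weak consequence suffices for us.

\begin{lemma}[Dvir, Liu~\cite{DL20}]\label{lem:dl}
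For all $\varphi,C>0$ and all sufficiently large $m$, the matrix $F_m$ is the sum of a complex matrix of rank at most $m/C$ and a matrix with at most $m^\varphi$ nonzero entries in each row and column.
\end{lemma}

\section{Algorithms for Batches of Sparse Convolutions}

We begin with the decomposition of the Fourier matrix. Lemma~\ref{lem:dl} is applied only once, to a matrix of constant size, and a Kronecker power amplifies the saving.

\ThmRigid*
\begin{proof}
Assume $\beta\leq1$, and set $\varphi=\beta/8$ and $C=8^{1/\varphi}$. Let $E$ be the $2q\times q$ matrix formed by the first $q$ columns of $F_{2q}$. By Lemma~\ref{lem:dl} we can fix $q\geq2^{1/\varphi}$ so that
\[E=S_0+P_0Q_0,\]
where $S_0$ has at most $(2q)^\varphi$ nonzero entries in each row and column, and the inner dimension of $P_0Q_0$ is at most $q/C$. Once the support of $S_0$ is fixed, this identity is a system of polynomial equations with algebraic coefficients. By the Nullstellensatz it has a solution in algebraic numbers, and we fix one.

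\emph{The Kronecker power.} Let $d=q^h$ and $A=E^{\otimes h}$. Then $A=\sum_{T\subseteq[h]}A_T$, where the Kronecker product $A_T$ has the factor $P_0Q_0$ at the positions in $T$ and $S_0$ elsewhere. Let $S_1$ be the sum of the terms with $|T|<\varphi h$. Since $2\leq q^\varphi$ and $2\varphi\leq 1$, the number of nonzero entries in any row or column of $S_1$ is at most
\[2^h\cdot(2q)^{\varphi h}\cdot(2q)^{\varphi h}\leq(4q^{2\varphi})^h\leq d^{4\varphi}.\]
For $|T|\geq\varphi h$ write $A_T=P_TQ_T$. Here $P_T$ has the factor $P_0$ on $T$ and $S_0$ elsewhere, while $Q_T$ has $Q_0$ on $T$ and the identity $I_q$ elsewhere. The inner dimension is at most $d\,C^{-\varphi h}=d/8^h$. Concatenating these at most $2^h$ factorizations gives
\[A=S_1+P_1Q_1,\qquad\text{with inner dimension at most } d/4^h.\]

\emph{From $A$ to $F_d$.} Let $\zeta=e^{\pi\ii/d}$, so that $F_d[u,v]=\zeta^{-u^2}\zeta^{(u+v)^2}\zeta^{-v^2}$. Index the columns of $A$ by numbers $u\in[d]$ through their base-$q$ digit vectors $\bar u\in[q]^h$. Then $A[\chi,u]=e^{2\pi\ii\langle\chi,\bar u\rangle/(2q)}$ for $\chi\in[2q]^h$. Define
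\[f(w)=\zeta^{(\sum_{p}w_pq^p)^2}\qquad\text{for } w\in[2q]^h.\]
The entries of $\bar u+\bar v$ are smaller than $2q$, so $f(\bar u+\bar v)=\zeta^{(u+v)^2}$. Expand $f$ in the characters of $\Z_{2q}^h$, as $f(w)=\sum_\chi\hat f_\chi\, e^{2\pi\ii\langle\chi,w\rangle/(2q)}$ with $|\hat f_\chi|\leq1$. This gives $\zeta^{(u+v)^2}=\sum_\chi\hat f_\chi A[\chi,u]A[\chi,v]$. With the diagonal matrices $G=\mathrm{diag}(\hat f_\chi)$ and $Z=\mathrm{diag}(\zeta^{-u^2})$ we obtain
\[F_d=ZA^\top GAZ=ZS_1^\top GS_1Z+(ZS_1^\top GP_1)(Q_1Z)+(ZQ_1^\top)(P_1^\top GAZ).\]
Take the first term as $S$. It has at most $d^{8\varphi}=d^\beta$ nonzero entries in each row and column. The other two terms concatenate to a product $PQ$ of inner dimension at most $2d/4^h\leq d/2^h=d^{1-\theta}$, where $\theta=1/\log_2q$.

\emph{Computation.} All the matrices above have at most $(2q)^h\leq d^2$ rows and columns, and the formulas can be evaluated directly with $\Ot{d^4}$ operations. Every resulting entry is a sum of $2^{O(h)}$ products of $\Oh{h}$ numbers. These numbers are roots of unity, the constant $1/(2q)$, and entries of the fixed matrices $S_0,P_0,Q_0$. So the entries are bounded by $d^{O(1)}$, and $\Oh{\log d}$ bits of precision suffice. Keeping the zeros of $S_0$ exact preserves the sparsity bound.
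\end{proof}

We now set up the proof of Theorem~\ref{thm:batch}. Assume $\eta\leq1$, and choose constants in the following order:
\begin{itemize}
\item $\beta=\eta/4$, and $q,\theta$ from Theorem~\ref{thm:rigid};
\item $\gamma=\theta/4$, and $K$ from Lemma~\ref{lem:mm};
\item $J=\lceil(4K+4)/\eta\rceil$.
\end{itemize}
Let $g=\lceil n^{1/J}\rceil$, let $d$ be the least power of $q$ with $d\geq2g$, and put
\[N=d^J=\Theta(n),\qquad B=Nd^{-\theta/2}.\]
The quantity $B$ is the budget for one vector of the batch.

Let $S,P,Q$ be approximations of the matrices from Theorem~\ref{thm:rigid} whose real and imaginary parts are $\Oh{\log n}$-bit dyadic rationals. \emph{Define} $F=S+PQ$. For any constant $c$ we can make $F$ agree with $F_d$ to within $n^{-c}$ in every entry. All arithmetic from now on is exact, and we deal with the difference between $F$ and $F_d$ at the very end.

We work with vectors indexed by $\Z_d^J$, viewed as arrays with $J$ axes. For $\alpha=1,\dots,J$ let
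\[\bP_\alpha=I_d^{\otimes(\alpha-1)}\otimes P\otimes I_d^{\otimes(J-\alpha)},\qquad
\bQ_\alpha=S^{\otimes(\alpha-1)}\otimes Q\otimes F^{\otimes(J-\alpha)}.\]
Let also $\bF=F^{\otimes J}$ and $\bS=S^{\otimes J}$. Since $PQ=F-S$, a telescoping sum gives
\begin{equation}\label{eq:split}
\bF=\bS+\bL,\qquad\text{where}\quad \bL=\sum_{\alpha=1}^J\bP_\alpha\bQ_\alpha.
\end{equation}
The matrix $\bS$ has at most $N^\beta$ nonzero entries in each row and column. The matrix $\bQ_\alpha$ maps a vector to an \emph{$\alpha$-table}, that is, an array whose axis $\alpha$ has length $r$ and whose other axes have length $d$. A table has $rd^{J-1}\leq Nd^{-\theta}$ entries.

The next lemma handles one sparse vector at a time.

\begin{lemma}\label{lem:single}
Let $x$ be a vector with $s$ nonzero entries, $u$ an $\alpha$-table, and $W$ a set of $s'$ positions in $\Z_d^J$.
\begin{enumerate}
\item The vectors $\bS x$ and $\bS^\top x$ have at most $sN^\beta$ nonzero entries, which can be listed in $\Ot{sN^\beta}$ time.
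\item The tables $\bQ_\alpha x$ and $\bP_\alpha^\top x$ can be computed in $\Oh{B+sd}$ time.
\item The entries of $\bP_\alpha u$ and $\bQ_\alpha^\top u$ in $W$ can be computed in $\Oh{B+s'd}$ time.
\item The entries of $\bL x$, $\bF x$ and $\bF^\top x$ in $W$ can be computed in $\Ot{B+sN^\beta+(s+s')d}$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, list the relevant columns or rows of $\bS$ and merge the contributions by sorting.

Let $R=S^{\otimes(\alpha-1)}\otimes I_r\otimes F^{\otimes(J-\alpha)}$. We can apply $R$ or $R^\top$ to an $\alpha$-table one axis at a time, as in Yates's algorithm~\cite{Yat37}. Each of the $J-1$ steps multiplies a $d\times d$ matrix by a $d\times rd^{J-2}$ matrix. As $J-2\geq K$, Lemma~\ref{lem:mm} bounds the cost by $\Oh{rd^{J-1+\gamma}}\leq\Oh{B}$.

To compute $\bQ_\alpha x$, first apply $Q$ along axis $\alpha$. Each nonzero entry of $x$ contributes to $r\leq d$ entries of the table. Then apply $R$. The table $\bP_\alpha^\top x$ needs only the first of these steps, with $P^\top$ in place of $Q$.

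An entry of $\bP_\alpha u$ is a linear combination of $r$ entries of $u$. An entry of $\bQ_\alpha^\top u$ is a linear combination of $r$ entries of $R^\top u$. This proves the third item. The fourth follows from the first three, using~\eqref{eq:split} and its transpose.
\end{proof}

The second lemma is where the vectors of a batch share work.

\begin{lemma}\label{lem:shared}
Let $\alpha,\alpha'\in\{1,\dots,J\}$ and let $u^1,\dots,u^t$ be $\alpha$-tables. Each of the following takes $\Oh{tB+Nd^{2K+2}}$ time.
\begin{enumerate}
\item Given $\alpha'$-tables $v^1,\dots,v^t$, compute $\sum_\ell(\bP_\alpha u^\ell)\circ(\bP_{\alpha'}v^\ell)$.
\item Given a diagonal $N\times N$ matrix $D$, compute the $t$ tables $\bP_{\alpha'}^\top D\,\bP_\alpha u^\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose two distinct axes that include $\alpha$ and $\alpha'$. Fixing the coordinates on the other $J-2$ axes selects a \emph{slice}. There are $d^{J-2}$ slices. A slice of a vector has $d^2$ entries, and a slice of an $\alpha$-table or an $\alpha'$-table has $rd$ entries. The maps $\bP_\alpha$ and $\bP_{\alpha'}$ act on each slice separately, by $d^2\times rd$ matrices $M,M'\in\{P\otimes I_d,\ I_d\otimes P\}$.

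Fix a slice. Let $U$ and $V$ be the $rd\times t$ matrices whose $\ell$-th columns are this slice of $u^\ell$ and of $v^\ell$, respectively.

In the first task, the required slice is the diagonal of $(MU)(M'V)^\top=M(UV^\top)M'^\top$. We compute $UV^\top$ by Lemma~\ref{lem:mm} and finish naively.

In the second task, let $D_0$ be the part of $D$ on the slice. The required slices are the columns of $(M'^\top D_0M)\,U$. We compute the bracket naively and multiply it by $U$ using Lemma~\ref{lem:mm}.

The naive steps take $\Oh{d^6}$ time. Since $rd\leq d^2$, the total cost of a slice is
\[\Oh{(t+(rd)^K)(rd)^{1+\gamma}+d^6}\leq\Oh{t\,rd^{1+2\gamma}+d^{2K+4}}.\]
Multiply by $d^{J-2}$ and use $rd^{J-1+2\gamma}\leq Nd^{-\theta+2\gamma}=B$.
\end{proof}

\ThmBatch*
\begin{proof}
We first pass to cyclic convolutions over $\Z_d^J$. Map each index in $[n]$ to its $J$ digits in base $g$. Sums of two digits are at most $2g-2<d$, so nothing wraps around. The entry $w$ of an integer convolution is then the sum of the entries of the cyclic convolution at those $e\in[2g-1]^J$ with $\sum_pe_pg^p=w$. There are at most $2^J$ such $e$, since each digit is determined modulo $g$ by $w$ and the lower digits. So it suffices to solve both tasks for cyclic convolutions, with $s$ larger by a constant factor.

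If $F$ were exactly $F_d$, orthogonality of characters would show that the cyclic convolution of $x$ and $y$ at $w$ equals
\begin{equation}\label{eq:conv}
\frac1N\Big(\bF^\top(\bF x\circ\bF y)\Big)_{-w}=\frac1N\sum_{\chi,i,j}\bF[\chi,-w]\,\bF[\chi,i]\,\bF[\chi,j]\,x_iy_j.
\end{equation}
We evaluate this expression exactly for our matrix $F$. Note that $\bF$ or $\bF^\top$ can be applied to one dense vector naively, axis by axis, in $\Oh{Nd}$ time. Let $s_\ell$ be the share of $s$ that belongs to the index $\ell$.

\emph{Task (a).} It suffices to compute the vector $\sum_\ell\bF x^\ell\circ\bF y^\ell$ and apply $\bF^\top$ to it once. By~\eqref{eq:split},
\[\bF x^\ell\circ\bF y^\ell=\bS x^\ell\circ\bF y^\ell+\bL x^\ell\circ\bS y^\ell+\bL x^\ell\circ\bL y^\ell.\]
In each of the first two terms, one factor has at most $s_\ell N^\beta$ nonzero entries. We list them, evaluate the other factor at those positions by Lemma~\ref{lem:single}, and add the products to an array shared by all $\ell$. This costs $\Ot{B+s_\ell N^\beta d}$ for each $\ell$.

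For the third term, compute all tables $\bQ_\alpha x^\ell$ and $\bQ_\alpha y^\ell$ by Lemma~\ref{lem:single}. The sum over $\ell$ equals
\[\sum_{\alpha,\alpha'}\ \sum_\ell\ \bP_\alpha(\bQ_\alpha x^\ell)\circ\bP_{\alpha'}(\bQ_{\alpha'}y^\ell),\]
which we obtain from $J^2$ applications of Lemma~\ref{lem:shared}(1).

\emph{Task (b).} Compute $D=\mathrm{diag}(\bF z)$ once. We need the entries at the positions $-W_\ell$ of
\[\bF^\top D\,\bF x^\ell=\bF^\top D\,\bS x^\ell+\bS^\top D\,\bL x^\ell+\bL^\top D\,\bL x^\ell.\]
In the first term, $D\bS x^\ell$ has at most $s_\ell N^\beta$ nonzero entries, and we apply Lemma~\ref{lem:single}(4) to this vector. The required entries of the second term depend on at most $s_\ell N^\beta$ entries of $\bL x^\ell$, which the same lemma provides. Together these cost $\Ot{B+s_\ell N^{2\beta}d}$ for each $\ell$.

The third term equals
\[\sum_{\alpha,\alpha'}\bQ_{\alpha'}^\top\Big(\bP_{\alpha'}^\top D\,\bP_\alpha(\bQ_\alpha x^\ell)\Big).\]
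For each pair $\alpha,\alpha'$ we compute the tables $\bQ_\alpha x^\ell$ by Lemma~\ref{lem:single}(2), transform all of them together by Lemma~\ref{lem:shared}(2), and read off the required entries by Lemma~\ref{lem:single}(3).

\emph{Running time.} Including the $\Oh{d^5}$ time to compute $S,P,Q$, both tasks take
\[\Ot{tB+sN^{2\beta}d+Nd^{2K+2}}\]
time. The choice of $J$ gives $d^{2K+2}\leq N^{\eta/2}$ and $N^{2\beta}d\leq N^{5\eta/8}$. Moreover $B=N^{1-\theta/(2J)}$. Hence $\delta=\theta/(3J)$ satisfies the claim, with room to absorb the logarithmic factors. All numbers involved have $\Oh{\log n}$ bits.

\emph{Rounding.} Let $X=n^{O(1)}$ bound the absolute values of the inputs. Each term of~\eqref{eq:conv} contains a product of $3J$ entries of $F$, and the entries of $F_d$ have modulus $1$. So each computed output differs from the true one by at most
\[tN^2X^2\big((1+n^{-c})^{3J}-1\big).\]
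This is below $1/2$ for a large enough constant $c$, which affects only constant factors in the running time. The true outputs are integers, and rounding recovers them.
\end{proof}

\section{Reductions for Convolution Problems}

We start with the main theorem. As in~\cite{LPV20}, rare colors go to $3$SUM. For frequent colors, Theorem~\ref{thm:batch} takes the place of the FFT.

\ThmMain*
\begin{proof}
By Lemma~\ref{lem:allints}, All-Integers $3$SUM is in $\Oh{n^{2-4\tau}}$ time for some $\tau\in(0,1/4]$. Let $\delta_0$ be the constant given by Theorem~\ref{thm:batch} for $\eta=\tau/2$. By the symmetry between $a$ and $b$, we may assume that the labelled sequences are $a,b$ or $a,c$. After sorting, we may also assume that the labels lie in $[2n]$. We denote them by $a'_i$, and by $b'_j$ or $c'_k$. Let $n_v$ be the number of occurrences of color $v$ in the three sequences, so that $\sum_vn_v=3n$.

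\emph{Rare colors.} Suppose $n_v\leq n^{1/2+\tau}$. If $n_v<n^{1/4}$, try all pairs $i,j$ of color $v$. Over all such colors this takes $\Oh{n^{5/4}}$ time. Otherwise, let $i,j,k$ range over the positions of color $v$ in $a,b,c$, and solve All-Integers $3$SUM on
\begin{align*}
A&=\{i+2na'_i\},& B&=\{j-2nb'_j\},& C&=\{k\}&&\text{if $a,b$ are labelled,}\\
A&=\{i+2na'_i\},& B&=\{j\},& C&=\{k+2nc'_k\}&&\text{if $a,c$ are labelled.}
\end{align*}
Since $|i+j-k|<2n$, the solutions are exactly the matches of color $v$. The numbers are polynomially bounded in $n_v$. The total time is of order
\[\sum_v n_v^{2-4\tau}\leq3n\cdot n^{(1/2+\tau)(1-4\tau)}\leq3n^{3/2-\tau}.\]

\emph{Frequent colors.} At most $3n^{1/2-\tau}$ colors remain. Partition their positions in the two labelled sequences into \emph{groups}, one for each combination of color and label. The two labelled positions of a match always lie in the same group. Call a group \emph{large} if it has at least $f=n^{(1-\delta_0)/2}$ positions.

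In a group that is not large, try all pairs of positions. Each pair determines the third position, so this takes $\Oh{nf}$ time in total.

Now fix a frequent color $v$, and number its large groups $1,\dots,t_v$. Let $x^\ell$ be the indicator vector of the positions of group $\ell$ in $a$.
\begin{itemize}
\item If $a,b$ are labelled, let $y^\ell$ be the indicator vector of the positions of group $\ell$ in $b$. A position $k$ with $c_k=v$ has a match in a large group if and only if $\sum_\ell(x^\ell*y^\ell)_k>0$. We use Theorem~\ref{thm:batch}(a).
\item If $a,c$ are labelled, let $W_\ell$ be the set of positions of group $\ell$ in $c$, and let $z$ be the indicator vector of $\{j:b_j=v\}$. A position $k\in W_\ell$ has a match if and only if $(x^\ell*z)_k>0$. We use Theorem~\ref{thm:batch}(b).
\end{itemize}
In both cases $s\leq2n$, so color $v$ costs $\Oh{t_vn^{1-\delta_0}+n^{1+\tau/2}}$. Since $\sum_vt_v\leq2n/f$, all frequent colors together cost
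\[\Oh{nf+\frac nf\cdot n^{1-\delta_0}+n^{1/2-\tau}\cdot n^{1+\tau/2}}=\Oh{n^{3/2-\delta_0/2}+n^{3/2-\tau/2}}.\]
The theorem follows with $\delta=\min(\delta_0,\tau)/2$.
\end{proof}

The next reduction rests on the fact that, for nonnegative integers $x$ and $y$, we have $x<y$ if and only if there is a $\lambda\geq1$ such that
\begin{equation}\label{eq:prefix}
\lfloor x/2^\lambda\rfloor=\lfloor y/2^\lambda\rfloor,\quad\text{and bit $\lambda-1$ is $0$ in $x$ and $1$ in $y$.}
\end{equation}
Such a $\lambda$ is unique. When the first condition holds, we say that $x$ and $y$ \emph{agree at level $\lambda$}. Equality is agreement at level $0$.

\ThmMinMax*
\begin{proof}
Replace the entries of $a$ and $b$ by their ranks in $[2n]$, giving equal ranks to equal entries. We run a binary search for all outputs in parallel. In each of $\Oh{\log n}$ rounds we have thresholds $w_k\in\{0,\dots,2n\}$, and we must decide for each $k$ whether its output is smaller than $w_k$. This is the case if and only if some pair $i+j=k$ satisfies
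\begin{align*}
&a_i<w_k\ \text{ and }\ b_j<w_k&&\text{for Min-Max,}\\
&a_i\leq b_j\ \text{ and }\ b_j<w_k&&\text{for $(\min,\leq)$,}\\
&a_i=b_j\ \text{ and }\ b_j<w_k&&\text{for $(\min,=)$.}
\end{align*}
Each line consists of two comparisons, on two different pairs out of the three numbers $a_i,b_j,w_k$. By~\eqref{eq:prefix}, a comparison is a disjunction of $\Oh{\log n}$ cases. Each case requires the pair to agree at some level, and possibly prescribes one bit of each of its members.

Choose one case for each of the two comparisons, and let their levels be $\lambda\leq\lambda'$. The two pairs share a member, and agreement at level $\lambda$ implies agreement at level $\lambda'$. So both cases hold if and only if
\begin{itemize}
\item all three numbers agree at level $\lambda'$,
\item the pair whose level is $\lambda$ agrees at level $\lambda$, and
\item each number has its prescribed bits.
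\end{itemize}
This is an instance of \monoeq. A position holding the number $x$ gets the color $\lfloor x/2^{\lambda'}\rfloor$. In the two sequences of the second condition it also gets the label $\lfloor x/2^\lambda\rfloor$. We switch off the positions that violate the third condition, and pad the sequences to length $2n$ with switched-off positions. One round thus takes $\Oh{\log^2n}$ calls.
\end{proof}

Finally, we turn to the problems for which Theorem~\ref{thm:batch} alone is enough.

\ThmDirect*
\begin{proof}
Let $\delta_0\leq1/2$ be the constant given by Theorem~\ref{thm:batch} for $\eta=1/4$, and let $f=n^{(1-\delta_0)/2}$. A call to that theorem with $t=\Oh{n/f}$ and $s=\Oh{n}$ takes $\Oh{n^{3/2-\delta_0/2}}$ time, and $nf=n^{3/2-\delta_0/2}$.

\emph{Equality.} For each value with fewer than $f$ occurrences in $a$ and $b$ together, enumerate all pairs of its occurrences. This takes $\Oh{nf}$ time in total. At most $2n/f$ values remain. Let $x^\ell$ and $y^\ell$ be the indicator vectors of the $\ell$-th of them in $a$ and in $b$. Their contribution to the output is $\sum_\ell x^\ell*y^\ell$, which is one call to Theorem~\ref{thm:batch}(a).

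\emph{Dominance.} Pass to ranks. The pairs with $a_i=b_j$ are counted by one Equality convolution. For each $\lambda$, the pairs satisfying~\eqref{eq:prefix} with $x=a_i$ and $y=b_j$ are counted by another one. In it, every entry is replaced by its quotient by $2^\lambda$, or by a fresh value if its bit $\lambda-1$ is wrong. Since $\lambda$ is unique, the sum of these $\Oh{\log n}$ results is the answer.

\emph{Minimum Witness.} Pad with zeros so that $n$ is a power of two. For each $k$ we maintain a dyadic interval that contains its minimum witness, if there is one. Initially it is $[n]$. Suppose the current intervals have length $L>f$. For each of the $n/L$ dyadic intervals $I$ of this length, let $x^I$ be $a$ restricted to the left half of $I$, and let $W_I$ be the set of those $k$ whose current interval is $I$. One call to Theorem~\ref{thm:batch}(b), with $z=b$, tells us for every $k$ whether the left half of its interval contains a witness. We keep the left half if it does, and the right half otherwise. After $\Oh{\log n}$ calls the intervals have length at most $f$, and we scan them in $\Oh{nf}$ time.

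All three problems are therefore in $\Oh{n^{3/2-\delta}}$ time for any $\delta<\delta_0/2$.

\emph{Hamming distances.} Cover the text by $\Oh{n/m}$ substrings of length at most $2m$, so that every window of length $m$ lies in one of them. For each substring, compute its Equality convolution with the reversed pattern, after renaming the symbols by sorting and padding with fresh symbols. This gives the number of matching positions in each window, and the Hamming distance is $m$ minus that number. The total time is $\Oh{(n/m)\cdot m^{3/2-\delta}}=\Oh{nm^{1/2-\delta}}$.
\end{proof}

\end{document}
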